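\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pk}{\mathbb P^k}
\newcommand{\Hd}{\mathcal H_d(\mathbb P^k)}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Continuity and simplicity of the Lyapunov spectrum]{Continuity and generic simplicity of the Lyapunov spectrum of endomorphisms of $\Pk(\C)$}
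\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each Lyapunov exponent of the measure of maximal entropy of an endomorphism of $\Pk(\C)$ depends continuously on the endomorphism, in every dimension and degree, and with no assumption of stability or hyperbolicity. This was known for the sum of the exponents, while the partial sums were only known to be plurisubharmonic. We also prove that the $k$ exponents are pairwise distinct on an open dense set of endomorphisms of full Lebesgue measure. These results are counterparts of the theorems of Avila--Eskin--Viana and Guivarc'h--Raugi on random matrix products.

The continuity theorem holds for all polynomial matrix cocycles over endomorphisms of $\Pk(\C)$, in any rank, jointly in the map and the cocycle. Its proof combines the three circles inequality in the parameter space with Demailly's approximation in the phase space.
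\end{abstract}

\maketitle

\subsection*{Notation}
We write $\Hd$ for the space of endomorphisms of $\Pk=\Pk(\C)$ of algebraic degree $d\ge2$, and $C_f$ for the critical set of $f$. The Fubini--Study form of a projective space is $\omega$, and $\vol$ is the associated probability measure. A \emph{form} is a homogeneous polynomial. Vectors $v\in\C^N$ are columns and covectors $\ell$ are rows; when they stand for points of $\P^{N-1}$ they have norm one. A \emph{general} point is a point outside a suitable proper algebraic subset. We abbreviate plurisubharmonic to psh. The constant $C$ may change from line to line.

\section{Introduction}

The Lyapunov exponent of the measure of maximal entropy of a rational map is a continuous function of the map \cite{Ma}. By a theorem of DeMarco \cite{dM}, it fails to be pluriharmonic exactly on the bifurcation locus of Ma\~n\'e--Sad--Sullivan and Lyubich \cite{MSS,Ly}. Both facts come from the expression of the exponent as the integral of $\log|f'|$.

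The measure of maximal entropy of $f\in\Hd$ has $k$ Lyapunov exponents
\[
\chi_1(f)\ge\dots\ge\chi_k(f),
\]
which are at least $\frac12\log d$ by Briend--Duval \cite{BD99}. Their sum is the integral of $\log|\jac f|$, and is a continuous psh function of $f$ \cite{BaB,DS10,Ph}. Its pluriharmonicity characterizes stability in the theory of Berteloot--Bianchi--Dupont \cite{BBD}, recently completed in \cite{BeBu,BJX}.

Much less is known about the individual exponents, which are subadditive limits rather than integrals. Pham \cite{Ph} showed that the partial sums $\chi_1+\dots+\chi_r$ are psh. This makes $\chi_1$ upper semicontinuous and $\chi_k$ lower semicontinuous, and gives no semicontinuity for the other exponents. The same argument provides the control of the smallest exponent which Bianchi and Rakhimov \cite{BR} need in order to move invariant measures in stable families. Explicit formulas are available only in special cases, such as polynomial skew products \cite{Jo}. To our knowledge, two basic questions have remained open for every $k\ge2$. Are the exponents continuous? Are they distinct for a typical map? The purpose of this paper is to answer both in the affirmative.

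These questions have a long history for products of independent random matrices. There, continuity is due to Furstenberg--Kifer \cite{FK} under an irreducibility assumption, to Bocker--Viana \cite{BV} in rank two, and to Avila--Eskin--Viana \cite{AEV} in general. Simplicity is due to Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}. Some of this extends to invertible cocycles with holonomies over hyperbolic systems, see \cite{BBB} for continuity in rank two and \cite{AV,BoV} for simplicity. For general continuous cocycles the exponents are not continuous \cite{Bo}. None of the positive results covers our situation. The differential degenerates on the critical set, which may meet the Julia set, there are no holonomies, and the base dynamics bifurcates with the parameter.

\subsection{Definitions and results}
Our first result holds on the whole parameter space, bifurcation locus included.

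\begin{theorem}\label{t:cont}
For all $k\ge1$ and $d\ge2$, the functions $\chi_1,\dots,\chi_k$ are continuous on $\Hd$.
\end{theorem}

In particular, the exponents are continuous in every holomorphic family of endomorphisms. We say that $f$ has \emph{simple spectrum} if $\chi_1(f)>\dots>\chi_k(f)$.

\begin{theorem}\label{t:simple}
For all $k,d\ge2$, the maps with simple spectrum form an open subset of $\Hd$ whose complement lies in a countable union of proper real algebraic subsets. In particular, this open set is dense and has full Lebesgue measure.
\end{theorem}

Both theorems follow from statements on \emph{polynomial cocycles}, in which the differential is replaced by any square matrix of forms whose determinant is not identically zero, see Theorems \ref{t:cont-gen} and \ref{t:criterion}. This generality is needed for an induction on the rank. Our arguments use that the maps are algebraic and that the measure is the one of maximal entropy. They do not cover polynomial-like maps, nor the other measures considered in \cite{BR}.

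The idea behind Theorem \ref{t:cont} is the following. The difficult parameters are those close to an algebraic locus on which the cocycle has extra invariant structure. Suppose that a parameter is at distance $e^{-t}$ from such a locus. By induction on the dimension, the exponent is continuous along the locus. The three circles inequality then shows that the finite-time exponent cannot drop before time $Kt$, for any fixed $K$. At times much larger than $t$, on the other hand, the parameter behaves like a generic one, and a drop would produce an invariant subbundle.

\subsection{Organization of the paper}
In Section \ref{s:cocycles} we introduce polynomial cocycles and prove the finite-time estimates that we need. In Section \ref{s:families} we consider their dependence on parameters and state the general versions of our results. The proofs are in Section \ref{s:proofs}. Appendix \ref{app} contains the algebraic properties of generic endomorphisms used for Theorem \ref{t:simple}.

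\section{Polynomial cocycles}\label{s:cocycles}

\subsection{Preliminary notions}
Let $F\colon\C^{k+1}\to\C^{k+1}$ be a homogeneous lift of $f\in\Hd$. Let $G=\lim d^{-n}\log\|F^n\|$ be its Green function and set $g_F:=G-\log\|\cdot\|$, a function on $\Pk$. The Green current is $T=\omega+dd^cg_F$, the measure of maximal entropy is $\mu=\mu_f=T^k$, and the Julia set $J$ is the support of $\mu$. We use the following facts, see \cite{DS10} and \cite{BD99,BD01,DNS}. The constants are uniform for $F$ in a compact set.
\begin{itemize}
\item[(M1)] The measure $\mu$ is ergodic, satisfies $f^*\mu=d^k\mu$, and gives no mass to hypersurfaces. The preimages of a point outside the postcritical set equidistribute to $\mu$. The map $f^n$ has $(1+o(1))d^{kn}$ repelling fixed points in $J$.
\item[(M2)] The function $g_F(x)$ is H\"older continuous in $(F,x)$. Hence, for some $\alpha>0$, we have $|\langle\mu_f-\mu_{f'},\varphi\rangle|\le C\|F-F'\|^\alpha\|\varphi\|_{\rm Lip}$.
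\item[(M3)] Every $\omega$-psh function $\varphi$ with $\sup\varphi=0$ satisfies $\|\varphi\|_{L^2(\mu)}\le C$. This is a weak form of the exponential estimate of \cite{DNS}.
\end{itemize}

\begin{definition}
A \emph{polynomial cocycle} of rank $N$ is a pair $p=(F,A)$, where $F$ is as above and $A$ is an $N\times N$ matrix of forms on $\C^{k+1}$ of a common degree $q\ge1$, with $\det A\not\equiv0$.
\end{definition}

For $x\in\Pk$ we set $A(x):=A(z)$, where $z$ is a lift of $x$ with $G(z)=0$. This matrix is defined up to a scalar of modulus one, which will play no role. We set
\[
A^n(x):=A(f^{n-1}x)\cdots A(x),\qquad u_n(p):=\frac1n\int\log\|A^n\|\,d\mu,\qquad \Lambda(p):=\inf_nu_n(p).
\]
The sequence $nu_n$ is subadditive, so that $u_n\to\Lambda$. By (M3), $\log\|A^{\pm1}\|$ is integrable. The cocycle therefore has finite Lyapunov exponents $\chi_1(p)\ge\dots\ge\chi_N(p)$, and
\begin{equation}\label{e:wedge}
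\chi_1(p)+\dots+\chi_r(p)=\Lambda(F,\wedge^rA).
\end{equation}
The $s$-th iterate $(F^s,A^s)$ is again a polynomial cocycle, with top exponent $s\Lambda(p)$. We recall three standard facts. Multiplying $A$ by a form $h$ adds $\Lambda(F,h)=\int\log|h|\,d\mu$ to all the exponents. A change of frame $P(x)$ with $\log\|P^{\pm1}\|\in L^1(\mu)$ preserves the exponents. Finally, the top exponent of a block triangular cocycle is the largest of the top exponents of its diagonal blocks \cite{FK}.

Our main example is $A_F:=(F_0\,\partial_jF_i-F_i\,\partial_jF_0)_{1\le i,j\le k}$. In the affine chart $\{z_0\ne0\}$ we have $Df=z_0F_0^{-2}A_F$, and so
\begin{equation}\label{e:Df}
\chi_i(f)=\chi_i(F,A_F)+\Lambda(F,z_0)-2\Lambda(F,F_0).
\end{equation}

\subsection{Estimates at finite time}
Here $p$ varies in a compact set of cocycles with given $d,q,N$, and the constants depend only on this set. Set
\[
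\theta:=C+\big|\log|\det A|\big|+\big|\log|\jac f|\big|,\qquad \Theta_n:=\frac1n\sum_{i=0}^{n-1}\theta\circ f^i .
\]
If $C$ is large enough then, for all unit covectors $\ell$, we have
\begin{equation}\label{e:Theta}
\big|\log\|\ell A^n(y)\|\big|\le n\,\Theta_n(y).
\end{equation}
By (M3), the functions $\Theta_n$ are uniformly bounded in $L^2(\mu)$.

Let $M:=\Pk\times\P^{N-1}$ be the space of pairs $w=(x,\ell)$, and let $\Omega$ be the sum of $qT$ on the first factor and $\omega$ on the second. Define
\[
\cL\varphi(x,\ell):=\frac1{d^k}\sum_{f(y)=x}\varphi\big(y,[\ell A(y)]\big)
\]
and
\[
\psi_n(x,\ell):=\frac1{d^{kn}}\sum_{f^n(y)=x}\log\|\ell A^n(y)\|,\qquad
H_n(x):=\frac1{d^{kn}}\sum_{f^n(y)=x}\log\|A^n(y)\|,
\]
where preimages are counted with multiplicity. We have $\psi_{n+1}=\psi_1+\cL\psi_n$. The entries of $A^n$ have degree at most $qd^n$, and $d^{-kn}(f^n)_*T=d^{-n}T$. Hence $\psi_n$ is $\Omega$-psh and $H_n$ is $qT$-psh, for every $n$. As $\int H_n\,d\mu=nu_n$, property (M3) gives a constant $C_0$ such that
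\begin{equation}\label{e:sup}
\psi_n\le H_n\le nu_n+C_0\qquad\text{everywhere.}
\end{equation}

\begin{lemma}\label{l:stat}
There is a probability measure $\nu$ on $M$ which projects to $\mu$, is invariant under $\tau(y,\ell):=(f(y),[\ell A(y)^{-1}])$, and satisfies $\int\psi_n\,d\nu\le n\Lambda(p)$ for all $n$.
\end{lemma}

\begin{proof}
Let $\nu$ be a limit of the Ces\`aro averages of $(\cL^*)^n(\mu\otimes\vol)$. All these measures project to $\mu$. If $\varphi$ is continuous, then $\cL\varphi$ is bounded, and continuous outside the preimage of a hypersurface of $\Pk$. Hence $\cL^*\nu=\nu$. The invariance follows from $\cL(\varphi\circ\tau)=\varphi$. Finally, $n\int\psi_1\,d\nu=\int\psi_n\,d\nu\le nu_n$ for all $n$, so that $\int\psi_1\,d\nu\le\Lambda(p)$.
\end{proof}

For $R>0$, let $\psi_n^R(w)$ be the supremum of $\psi_n$ on the ball $B(w,e^{-Rn})\subset M$.

\begin{lemma}\label{l:slow}
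For every $\eps>0$ there is $R>0$ such that, for all $n\ge1$,
\begin{enumerate}
\item $|u_n(p)-u_n(p')|\le\eps$ whenever $\|p-p'\|\le e^{-Rn}$; in particular, $u_n$ is continuous;
\item $\int(\psi_n^R-\psi_n)\,d\nu\le\eps n$ for every measure $\nu$ on $M$ which projects to $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $R_1$ such that $\int_{\{\Theta_n>R_1\}}\Theta_n\,d\mu\le\eps/4$ for all $n$ and $p$. Let $\tilde A:=e^{qg_F}A$ be the value of $A$ at unit lifts. We can assume that \eqref{e:Theta} also holds for $\tilde A$. The functions $\|\tilde A^n(x)\|$ and $\|\ell\tilde A^n(x)\|$ are Lipschitz in $(p,x,\ell)$, with constant $C^n$.

(1) By (M2), the correction $q\int g_F\,d\mu$ is continuous in $F$, so we can work with $\tilde A$. Replacing $\log\|\tilde A^n\|$ by $\max(\log\|\tilde A^n\|,-R_1n)$ changes its integral by at most $\eps n/4$. The new function is Lipschitz in $(p,x)$ with constant $(Ce^{R_1})^n$, and we conclude by (M2).

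(2) Let $(x',\ell')\in B((x,\ell),e^{-Rn})$. Call $y\in f^{-n}(x)$ \emph{good} if $\Theta_n(y)\le R_1$. In this case $|\jac f^n(y)|\ge e^{-R_1n}$, while the $C^2$ norm of $f^n$ is at most $C^n$. By the inverse function theorem there is $R_2=R_2(R_1)$ such that the inverse branch of $f^n$ sending $x$ to $y$ is defined on $B(x,e^{-R_2n})$ and is $e^{R_2n}$-Lipschitz. Let $y'$ be the image of $x'$ under this branch. Distinct good points $y$ give distinct points $y'$. Since $\|\ell\tilde A^n(y)\|\ge e^{-R_1n}$ and $g_F$ is H\"older, for large $R$ we have
\[
\log\|\ell'A^n(y')\|\le\log\|\ell A^n(y)\|+\eps n/2 .
\]
Match the remaining preimages $y$ of $x$ arbitrarily with the remaining preimages $y'$ of $x'$. For these pairs the difference of the two logarithms is at most $2n\Theta_n(y)$, because $\log\|A\|\le\inf\theta$. Averaging over $y$ and integrating in $x$ gives the result.
\end{proof}

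The next lemma says that the set where a quasi-psh function is very negative is exponentially close to an algebraic set of bounded degree. It is a quantitative form of Demailly's proof \cite{De92} of Siu's theorem.

\begin{lemma}\label{l:demailly}
Given $\delta,R>0$, there are $m,C\ge1$ and a bidegree with the following property. For every large $n$ and every $\Omega$-psh function $\varphi\le0$ on $M$, there is a set $\cS$ of at most $C$ bihomogeneous polynomials, of that bidegree and of norm one, such that
\begin{enumerate}
\item if $\varphi\le-\delta n$ on $B(w,e^{-Rn})$, then $|P(w)|\le e^{-n}$ for all $P\in\cS$;
\item $m\varphi\le C+\max\big(-n,\ \max_{P\in\cS}\log|P|\big)$ on $M$.
\end{enumerate}
Here $P$ is evaluated at unit lifts.
\end{lemma}

\begin{proof}
Fix an integer $m$ with $m\delta\ge R\dim M+3$. Up to the bounded function $qg_F$, the function $\varphi$ is the weight of a semipositive singular metric on $\cO(q,1)$. By the Ohsawa--Takegoshi theorem (see \cite[Chapter 13]{De12}), there is a fixed ample line bundle $L_0$ such that, for every $w\in M$, some section $P$ of $\cO(mq,m)\otimes L_0$ satisfies
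\[
\|P\|_\varphi^2:=\int_M|P|^2e^{-2m\varphi}\le1\qquad\text{and}\qquad|P(w)|\ge C^{-1}e^{m\varphi(w)} .
\]
Choose a basis $(P_i)$ of the space of sections with $\|P\|_\varphi<\infty$ which is orthonormal for the unweighted $L^2$ norm and orthogonal for $\|\cdot\|_\varphi$. Set $a_i:=1/\|P_i\|_\varphi\le1$ and $\cS:=\{P_i:a_i\ge e^{-n}\}$. We get $e^{2m\varphi}\le C\sum a_i^2|P_i|^2$, which implies (2). In the situation of (1), the mean value inequality on $B(w,e^{-Rn})$ gives $a_i|P_i(w)|\le Ce^{(R\dim M-m\delta)n}\le Ce^{-3n}$. This implies (1) for large $n$.
\end{proof}

\section{Holomorphic families of polynomial cocycles}\label{s:families}

\subsection{General definitions}
The cocycles with given $d,q,N$ form a Zariski open subset $\cP$ of a complex vector space. The function $\Lambda$ is psh on $\cP$, by Pham's argument \cite{Ph}, see also \cite[Proposition 3.2]{BR}. Indeed, $nu_n(p)$ is the integral of $\log\|A(F^{n-1}z)\cdots A(z)\|$, which is psh in $(p,z)$, against the slice at $p$ of the horizontal current $(dd^c_{p,z}\max(G,0))^{k+1}$. So $u_n$ is psh by \cite[Theorem 2.1]{DS06}, and $u_{2^n}$ decreases to $\Lambda$.

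The following consequence is the first key point of the paper. What matters is that $K$ is arbitrary.

\begin{proposition}\label{p:convex}
Let $p_j\to p_0$ and $p_j'\to p_0$ in $\cP$. Assume that $\Lambda(p_j')\to\Lambda(p_0)$ and that $\|p_j-p'_j\|\le e^{-t_j}$, where $t_j\to\infty$. Then, for every $K\ge1$,
\[
\liminf_{j\to\infty}\ \min_{n\le Kt_j}u_n(p_j)\ge\Lambda(p_0).
\]
\end{proposition}

\begin{proof}
Fix $\eps>0$, let $R\ge1$ be given by Lemma \ref{l:slow}, and set $L:=RK$. Let $m_j(t)$ be the supremum of $\Lambda$ on the closed ball of center $p_j$ and radius $e^{-t}$. By upper semicontinuity there is $t_*$ such that $m_j(t_*)\le\Lambda(p_0)+\eps/L$ for all large $j$. By assumption, $m_j(t_j)\ge\Lambda(p_0)-o(1)$. Since $\Lambda$ is psh, $m_j$ is convex on $[t_*,\infty)$. Therefore
\[
m_j(Lt_j)\ge m_j(t_j)-\frac{(L-1)t_j}{t_j-t_*}\big(m_j(t_*)-m_j(t_j)\big)\ge\Lambda(p_0)-\eps-o(1).
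\]
If $n\le Kt_j$, then $e^{-Lt_j}\le e^{-Rn}$. As $\Lambda\le u_n$, Lemma \ref{l:slow} gives $m_j(Lt_j)\le u_n(p_j)+\eps$. The assertion follows.
\end{proof}

\subsection{Irreducibility notions and general statements}

\begin{definition}
A cocycle $(F,A)$ is \emph{reducible in degree $m$} if there are $0<r<N$ and a rational map $V$ from $\Pk$ to the Grassmannian of $r$-planes in $\C^N$, with Pl\"ucker coordinates given by forms of degree $m$, such that $A(x)V(x)=V(f(x))$ for general $x$.

It is \emph{strongly irreducible} if there is no algebraic subset $Y\subset M$ whose general fiber $Y_x$ is a non-empty finite union of proper linear subspaces and satisfies $Y_{f(x)}A(x)=Y_x$.
\end{definition}

\begin{theorem}\label{t:cont-gen}
For all $d,q,N$, the exponents $\chi_1,\dots,\chi_N$ are continuous on $\cP$.
\end{theorem}

By \eqref{e:Df}, this implies Theorem \ref{t:cont}. The next criterion will give Theorem \ref{t:simple}. We set
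\[
\Sigma:=C_f\cup\{\det A=0\}\qquad\text{and}\qquad X^*:=\Pk\setminus\bigcup_{n\ge0}f^n(\Sigma).
\]

\begin{theorem}\label{t:criterion}
Let $p=(F,A)$ be strongly irreducible of rank $N\ge2$. Assume that there is a repelling periodic point $o\in J\cap X^*$, of period $s$, such that the $N$ eigenvalues of $A^s(o)$ have pairwise distinct moduli. Then $\chi_1(p)>\chi_2(p)$.
\end{theorem}

\section{Proof of main results}\label{s:proofs}

We prove Theorem \ref{t:cont-gen} in Sections \ref{ss:scale} to \ref{ss:red}, and Theorems \ref{t:criterion} and \ref{t:simple} in Sections \ref{ss:stationary} and \ref{ss:gap}.

By \eqref{e:wedge}, Theorem \ref{t:cont-gen} reduces to the continuity of $\Lambda$. In rank one, $\Lambda=u_1$ is continuous. We fix $N\ge2$ and assume that $\Lambda$ is continuous in all smaller ranks, for all $d$ and $q$. We show that $\Lambda$ is continuous on every irreducible Zariski closed subset $W\subseteq\cP$, by induction on $\dim W$. Thus we may also assume that $\Lambda$ is continuous on every proper Zariski closed subset of $W$.

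Since $\Lambda$ is upper semicontinuous, we suppose for a contradiction that there are $\delta>0$ and $p_j\to p_0$ in $W$ such that
\begin{equation}\label{e:drop}
\Lambda(p_j)\le\Lambda_0-4\delta\quad\text{for all }j\ge1,\qquad\text{where }\Lambda_0:=\Lambda(p_0).
\end{equation}

\subsection{Choice of a time scale}\label{ss:scale}
Let $k_0\subset\C$ be a countable algebraically closed field over which $W$ is defined.

\begin{lemma}\label{l:scale}
After passing to a subsequence, there are integers $n_j$ such that
\begin{enumerate}
\item[(T1)] $j!$ divides $n_j$;
\item[(T2)] $\log|h(p_j)|=o(n_j)$ for every polynomial $h$ over $k_0$ which is not identically zero on $W$;
\item[(T3)] $u_{Kn_j}(p_j)\to\Lambda_0$ for every integer $K\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be as in (T2). Since $\Lambda$ is continuous on $W\cap\{h=0\}$, \eqref{e:drop} shows that $h(p_j)\ne0$ for large $j$. Set $t_j(h):=1+\big\lceil\,|\log|h(p_j)||\,\big\rceil$. We claim that, for every $K$,
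\begin{equation}\label{e:plateau}
\liminf_{j\to\infty}\ \min_{n\le Kt_j(h)}u_n(p_j)\ge\Lambda_0 .
\end{equation}
If $h(p_0)\ne0$, then $t_j(h)$ is bounded, and \eqref{e:plateau} follows from the continuity of each $u_n$. If $h(p_0)=0$, the {\L}ojasiewicz inequality gives $a>0$ and points $p_j'\in W\cap\{h=0\}$ with $\|p_j-p_j'\|\le C|h(p_j)|^a$. By the induction assumption $\Lambda(p_j')\to\Lambda_0$, so Proposition \ref{p:convex} gives \eqref{e:plateau}.

Enumerate the polynomials in (T2) as $h_1,h_2,\dots$. By \eqref{e:plateau} we can pass to a subsequence for which $t_j:=\max_{i\le j}t_j(h_i)$ is finite and $u_n(p_j)\ge\Lambda_0-1/j$ for all $n\le j\cdot j!\,t_j$. Set $n_j:=j!\,t_j$. Then (T1), (T2) and the lower bound in (T3) hold. By (T1) and subadditivity, $\limsup u_{Kn_j}(p_j)\le u_m(p_0)$ for every $m$. This gives the upper bound.
\end{proof}

\subsection{From a drop of the exponent to an invariant subbundle}\label{ss:key}
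The following proposition is the second key point.

\begin{proposition}\label{p:key}
There are integers $s\ge1$ and $m\ge0$ such that, for infinitely many $j$, the $s$-th iterate of $p_j$ is reducible in degree $m$.
\end{proposition}

We will work over a field in which quantities that are exponentially small in $n_j$ become zero. Such fields are used in \cite{FG,Lu} to study degenerating rational maps. Step 3 is a version of Furstenberg's argument \cite{Fu} on the subspaces charged by a stationary measure.

\begin{proof}
An index $j$ marks the objects attached to $p_j$.

\smallskip\noindent
\textbf{Step 1: the residue field.}
Fix a non-principal ultrafilter $\cU$ on $\mathbb N$. ``For most $j$'' means for all $j$ in some element of $\cU$. Let $\K$ be the ultrapower of $\C$, an algebraically closed field. For $a=(a_j)\in\K$ set
\[
|a|_\cU:=\lim_\cU|a_j|^{1/n_j}\in[0,\infty].
\]
Then $\cO:=\{|a|_\cU\le1\}$ is a valuation ring of $\K$, with maximal ideal $\{|a|_\cU<1\}$. Let $\F$ be its residue field.

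The sequence $(p_j)$ defines a pair $p=(F,A)$ over $\K$. By (T2), the field $k_0(p)$ generated by its coefficients is contained in $\cO$. Take a maximal subfield of $\cO$ containing $k_0(p)$. It is algebraically closed, since $\cO$ is integrally closed in $\K$. It maps onto $\F$, since an element with transcendental residue could be adjoined to it. We identify $\F$ with this subfield. Thus $\F\subset\cO\subset\K$, and \emph{$p$ is defined over $\F$}.

Points of $M(\K)$ are classes of sequences in $M$, and unit lifts define a reduction map $\red\colon M(\K)\to M(\F)$. Let $P=(P_j)$ be a bihomogeneous polynomial over $\cO$. The reduction of $P$ vanishes at $\red(w)$ if and only if, for some $c>0$, we have $|P_j(w_j)|\le e^{-cn_j}$ for most $j$.

\smallskip\noindent
\textbf{Step 2: an algebraic set of positive measure.}
Let $\nu_j$ be given by Lemma \ref{l:stat}. By Loeb's theorem \cite{Lo}, there is a probability measure on $M(\K)$ which gives the mass $\lim_\cU\nu_j(E_j)$ to the ultraproduct of any sequence of Borel sets $E_j\subset M$. By Step 1, the preimage under $\red$ of an algebraic subset of $M(\F)$ is a countable union of such ultraproducts. We can therefore push this measure forward to a probability measure $\bar\nu$ on the $\sigma$-algebra generated by the algebraic subsets of $M(\F)$.

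Let $h\neq0$ be a form on $\F^{k+1}$. Then $\log\|h_j\|=o(n_j)$, and by (M3) we have $\lim_\cU\mu_j(\{|h_j|\le e^{-cn_j}\})=0$ for all $c>0$. Hence
\begin{equation}\label{e:null}
\bar\nu\big(\{h=0\}\times\P^{N-1}\big)=0 .
\end{equation}
Reduction commutes with $\tau$ at the points where $\det A$ is a unit of $\cO$. By \eqref{e:null} and the invariance of the $\nu_j$, the measure $\bar\nu$ is $\tau$-invariant.

Let $R$ be given by Lemma \ref{l:slow} for $\eps=\delta$. Set $\varphi_j:=\psi_{n_j}-n_ju_{n_j}-C_0$, computed for $p_j$. By \eqref{e:sup}, $\varphi_j\le0$. Let $\varphi_j^R(w)$ be its supremum on $B(w,e^{-Rn_j})$. Lemmas \ref{l:stat} and \ref{l:slow}, together with \eqref{e:drop} and (T3), give
\[
\int\varphi_j^R\,d\nu_j\le-2\delta n_j\qquad\text{for large }j .
\]
Since $\varphi_j\le\varphi_j^R\le0$, \eqref{e:Theta} shows that $\varphi_j^R/n_j$ is bounded in $L^2(\nu_j)$. By the Cauchy--Schwarz inequality, $\nu_j(\{\varphi_j^R\le-\delta n_j\})$ is bounded below by a positive constant.

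Let $\cS_j$ be given by Lemma \ref{l:demailly} for $\varphi_j$ and $n_j$. These sets define finitely many polynomials over $\cO$. Let $Z\subseteq M(\F)$ be the common zero set of their reductions. By Lemma \ref{l:demailly}(1), we have $\bar\nu(Z)>0$.

\smallskip\noindent
\textbf{Step 3: an invariant subvariety.}
Let $Y\subseteq Z$ be an irreducible subvariety of positive measure and of minimal dimension. Its proper algebraic subsets have measure zero, and it dominates $\Pk$ by \eqref{e:null}. By Poincar\'e recurrence, $Y\cap\tau^{-s}(Y)$ has positive measure for some $s\ge1$, and is then Zariski dense in $Y$. So $Y_y\subseteq Y_{f^s(y)}A^s(y)$ for general $y$. General fibers of $Y$ have the same pure dimension and the same degree. Hence
\begin{equation}\label{e:inv}
Y_{f^s(y)}A^s(y)=Y_y\qquad\text{for general }y .
\end{equation}
Suppose that the general fiber $Y_x$ does not span the space of covectors. Then its annihilator $V(x)$ makes the $s$-th iterate of $p$ reducible over $\F$, in some degree $m$. This amounts to finitely many polynomial conditions on the coefficients of $p$ and $V$. They hold for most $j$, and the proposition follows. It remains to show that the general fiber of $Y$ cannot span. We assume from now on that it does.

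\smallskip\noindent
\textbf{Step 4: back to $\C$.}
Since $\F\subset\K$, equations for $Y$ define algebraic sets $Y_j\subset M$. Since $p$ is defined over $\F$, the relation \eqref{e:inv} holds over $\K$, and so it holds \emph{exactly} for $Y_j$ and $p_j$, for most $j$.

Let $w_j\in Y_j$ maximize $\max_{P\in\cS_j}|P|$. Then $\red((w_j))\in Y\subseteq Z$, so this maximum is exponentially small in $n_j$. By Lemma \ref{l:demailly}(2) and (T3), there is $c>0$ such that, for most $j$,
\begin{equation}\label{e:slowY}
\psi_{n_j}\le(\Lambda_0-c)\,n_j\qquad\text{on }Y_j .
\end{equation}

Let $X_j$ be the compact set of all $x\in\Pk$ such that $(Y_j)_x$ contains $N$ unit covectors whose determinant has modulus at least $e^{-n_j}$. We claim that
\begin{equation}\label{e:span}
\lim_\cU\mu_j(X_j)=1 .
\end{equation}
Indeed, over $\F$ there are an open set $U=\{h\ne0\}\subset\Pk$, a finite surjective morphism $U'\to U$, and $N$ sections of $Y$ over $U'$ which are linearly independent at every point. A point $x\in\Pk(\K)$ whose reduction lies in $U$ is an $\cO$-point of $U$. It lifts to an $\cO$-point of $U'$, because $\cO$ is integrally closed in $\K$. We get $N$ points of $Y(\K)$ above $x$ with independent reductions. So $x_j\in X_j$ for most $j$, and \eqref{e:span} follows from \eqref{e:null}.

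\smallskip\noindent
\textbf{Step 5: the contradiction.}
Fix $K\ge1$. Take $j$ such that \eqref{e:inv} and \eqref{e:slowY} hold and $s$ divides $n:=n_j$. For simplicity we write $f,A,\mu$ for $f_j,A_j,\mu_j$. Given $y_0=x$, choose successively $y_i\in f^{-n}(y_{i-1})$ uniformly at random, for $1\le i\le K$. For $\ell\in(Y_j)_x$ set
\[
\ell_i:=\ell A^{in}(y_i)\qquad\text{and}\qquad\xi_i:=\frac1n\log\frac{\|\ell_i\|}{\|\ell_{i-1}\|}.
\]
For $\mu$-almost every $x$, all the points $(y_i,[\ell_i])$ lie in $Y_j$, by \eqref{e:inv}. Thus
\[
\mathbb E(\xi_i\mid y_1,\dots,y_{i-1})=\frac1n\psi_n(y_{i-1},[\ell_{i-1}])\le\Lambda_0-c,\qquad|\xi_i|\le\Theta_n(y_i).
\]
By the orthogonality of martingale differences,
\[
\mathbb E\Big(\frac1n\log\|\ell A^{Kn}(y_K)\|-K(\Lambda_0-c)\Big)^+\le\sigma(x):=\Big(\sum_{i=1}^K\mathbb E\,\Theta_n(y_i)^2\Big)^{1/2},
\]
and $\int\sigma\,d\mu\le C\sqrt K$. For $x\in X_j$ we apply this to $N$ covectors $\ell^1,\dots,\ell^N$ as in the definition of $X_j$. Since $\|B\|\le Ce^n\max_a\|\ell^aB\|$ for every matrix $B$, we obtain
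\[
H_{Kn}(x)/n\le K(\Lambda_0-c)+N\sigma(x)+C .
\]
Outside $X_j$ we have $H_{Kn}/n\le CK$. We integrate, divide by $K$, and use \eqref{e:span}. This gives
\[
\lim_\cU u_{Kn_j}(p_j)\le\Lambda_0-c+C/\sqrt K,
\]
where $c$ and $C$ do not depend on $K$. For large $K$ this contradicts (T3).
\end{proof}

\subsection{The reducible case and the end of the proof of continuity}\label{ss:red}

\begin{proof}[End of the proof of Theorem \ref{t:cont-gen}]
By Proposition \ref{p:key}, after passing to an iterate and a subsequence, all the $p_j=(F_j,A_j)$ are reducible in the same degree $m$, with subspaces $V_j$ of the same dimension $r$. We normalize the Pl\"ucker coordinates of $V_j$ to have total norm one, and assume that they converge. After permuting the coordinates of $\C^N$, the Pl\"ucker coordinate $h_j$ along $e_1\wedge\dots\wedge e_r$ has a limit $h_0\not\equiv0$.

Then $V_j$ is spanned by the first $r$ columns of the matrix $P_j$ below, where the entries of $Q_j$ are Pl\"ucker coordinates up to sign:
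\[
P_j:=\begin{pmatrix}h_jI&0\\Q_j&h_jI\end{pmatrix},\qquad
P_j':=\begin{pmatrix}h_jI&0\\-Q_j&h_jI\end{pmatrix}=h_j^2P_j^{-1}.
\]
The matrices $B_j:=(P_j'\circ F_j)\,A_j\,P_j$ consist of forms of a fixed degree and are block triangular. They converge to the matrix $B_0$ given by the same formula, and $\det B_0\not\equiv0$. Let $B_j'$ and $B_j''$ be the diagonal blocks. For all $j$, including $j=0$, we have
\[
\Lambda(p_j)+2\Lambda(F_j,h_j)=\Lambda(F_j,B_j)=\max\big(\Lambda(F_j,B_j'),\Lambda(F_j,B_j'')\big).
\]
By the induction on the rank, $\Lambda(p_j)\to\Lambda(p_0)$. This contradicts \eqref{e:drop} and completes the proof.
\end{proof}

\subsection{Regularity of a stationary measure}\label{ss:stationary}
We now fix a strongly irreducible cocycle $p=(F,A)$ of rank $N\ge2$. The \emph{potential} of a probability measure $\eta$ on the projective space of vectors is $U_\eta(\ell):=\int\log|\ell v|\,d\eta(v)$. Its Lelong number at $\ell$ is $\eta(\ker\ell)$.

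\begin{lemma}\label{l:eigen}
There are an $\Omega$-psh function $\psi$ on $M$, with $\psi_1+\cL\psi-\psi$ constant, and a measurable family of probability measures $\eta_x$ such that, for $\mu$-almost every $x$,
\[
\eta_x=\frac1{d^k}\sum_{f(y)=x}A(y)_*\eta_y\qquad\text{and}\qquad\psi(x,\cdot)=U_{\eta_x}+c(x),
\]
where $c(x)$ is finite and bounded above.
\end{lemma}

\begin{proof}
Let $\varphi_n$ be $\psi_n$ minus its mean for $\mu\otimes\vol$. The functions $\varphi_n$ lie in a compact convex set of $\Omega$-psh functions. On this set, convergence in $L^1$ implies convergence in $L^1(\mu\otimes\vol)$, because this measure has continuous potentials \cite{DS10}. The map $\varphi\mapsto\psi_1+\cL\varphi$ is continuous, and sends $\varphi_n$ to $\varphi_{n+1}$ plus a constant. So any limit $\psi$ of the Ces\`aro averages of the $\varphi_n$ has the first property.

Set $\eta_x^n:=d^{-kn}\sum_{f^n(y)=x}A^n(y)_*\vol$. Its potential differs from $\varphi_n(x,\cdot)$ by a constant. Along a further subsequence, the Ces\`aro averages of $\int\delta_x\otimes\eta_x^n\,d\mu$ converge to a measure $\int\delta_x\otimes\eta_x\,d\mu$. The first identity follows as in Lemma \ref{l:stat}. To get the second one, test against $a(x)b(\ell)$, with $a,b$ continuous and $\int b\,d\vol=0$, and pass to the limit. Finally, $c(x)$ is equal to $\int\psi(x,\cdot)\,d\vol$ up to a constant.
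\end{proof}

\begin{lemma}\label{l:lelong}
The Lelong numbers of $\psi$ vanish on $X^*\times\P^{N-1}$.
\end{lemma}

\begin{proof}
Let $\lambda(w)$ be the Lelong number at $w$, and suppose that its supremum $c$ on $X^*\times\P^{N-1}$ is positive. By Siu's theorem \cite{Siu}, the sets $E_t:=\{\lambda\ge t\}$, $t>0$, are algebraic. They stabilize as $t$ increases to $c$, so the supremum is attained. For $x\in X^*$, the equation satisfied by $\psi$ gives
\[
\lambda(x,\ell)=d^{-k}\sum_{f(y)=x}\lambda(y,[\ell A(y)]),
\]
and all the points $y$ are in $X^*$. Hence $(E_c)_xA(y)\subseteq(E_c)_y$ whenever $f(y)=x\in X^*$. By (M1), the preimages of a point of $X^*$ are Zariski dense. So $E_c$ dominates $\Pk$. Let $E'_x$ be the union of the top-dimensional components of $(E_c)_x$. Comparing degrees, we get $E'_{f(y)}A(y)=E'_y$ for general $y$.

Lelong numbers do not decrease under restriction. So, for $\mu$-almost every $x$, we have $\eta_x(\ker\ell)\ge c$ for all $\ell\in E'_x$. Suppose that a component of $E'_x$ spans the space of covectors. Then it contains a sequence $(\ell_i)$ any $N$ terms of which are independent. Each $v$ lies in at most $N-1$ of their kernels, so $\sum_i\eta_x(\ker\ell_i)\le N-1$, which is absurd. Thus the linear spans of the components of $E'_x$ are proper subspaces, for general $x$. Their union contradicts the strong irreducibility.
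\end{proof}

For $0<\rho<1/2$, set $\kappa(x,\rho):=\sup_\ell\eta_x(\{v:|\ell v|\le\rho\})$.

\begin{lemma}\label{l:nonconc}
For all $x_0\in X^*$ and $\eps,L>0$, there are a neighbourhood $U$ of $x_0$ and $C>0$ such that
\[
\mu(\{x\in U:\kappa(x,\rho)>\eps\})\le C\rho^L\qquad\text{for all }\rho .
\]
In particular, for almost every $x$, the measure $\eta_x$ gives no mass to hyperplanes.
\end{lemma}

\begin{proof}
We use Kaufmann's version \cite{Ka} of Skoda's theorem: if a psh function $\varphi$ has zero Lelong number at a point, then $e^{-\varphi}$ is integrable near this point for every Monge--Amp\`ere measure with H\"older potential. By (M2), Lemma \ref{l:lelong} and the compactness of $\P^{N-1}$, for every $m$ there is $U\ni x_0$ such that $e^{-m\psi}$ is integrable for $\mu\otimes\vol$ on $U\times\P^{N-1}$.

If $\kappa(x,\rho)>\eps$, then $\psi(x,\cdot)\le C+\eps\log\rho$ on a ball of radius $\rho$, by Lemma \ref{l:eigen}. Hence $\int e^{-m\psi(x,\cdot)}d\vol\ge C^{-1}\rho^{2N-m\eps}$. The estimate follows from Markov's inequality, with $m\eps\ge2N+L$. For the last assertion, let $\rho\to0$ and recall that $\mu(X^*)=1$.
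\end{proof}

\subsection{The gap between the exponents and the proof of simplicity}\label{ss:gap}
With Lemma \ref{l:nonconc} at hand we can follow the martingale method of Guivarc'h and Raugi \cite{GR}, see also \cite[Chapter III]{BL}.

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Let $\gamma\colon U\to U$ be the contracting inverse branch of $f^s$ fixing $o$, on a small neighbourhood $U$ of $o$ where $A^s$ is invertible. For $x\in U$ and $r\ge0$, set
\[
D_r(x):=A^s(\gamma x)A^s(\gamma^2x)\cdots A^s(\gamma^rx),\qquad\eta_{x,r}:=D_r(x)_*\eta_{\gamma^rx}.
\]
For almost every $x$, none of the measures $\eta_{x,r}$ charges a hyperplane. So $B_*\eta_{x,r}$ is defined for every matrix $B\ne0$.

\smallskip\noindent
\textbf{Claim.} For almost every $x\in U$, a matrix $B\ne0$ such that $B_*\eta_{x,r}$ is independent of $r$ has rank one.

\smallskip
For $E\subset U$ we have $\mu(\gamma^rE)=d^{-ksr}\mu(E)$. Apply Lemma \ref{l:nonconc} at $o$, with $L$ large, and the Borel--Cantelli lemma. For almost every $x\in U$ we get
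\begin{equation}\label{e:BC}
\kappa(\gamma^rx,e^{-br})\to0\quad\text{as }r\to\infty,\qquad\text{for every }b>0 .
\end{equation}
The factors of $D_r(x)$ converge to $A^s(o)$. By the Poincar\'e--Perron theorem, the limit of $\frac1r\log\|\ell D_r(x)\|$ exists for all $\ell\ne0$ and takes $N$ distinct values. The associated filtration is thus a complete flag.

Assume that $B$ has rank at least two. Its row space then contains covectors $\ell,\ell'$ with growth rates $a>a'$. By \eqref{e:BC} with $b=(a-a')/2$, the law of $\ell'v/\ell v$ under $\eta_{x,r}$ tends to the Dirac mass at $0$. This law depends only on $B_*\eta_{x,r}$, and for $r=0$ it has no atom. The Claim follows.

\smallskip
Since $o\in J$, we have $\mu(U)>0$. By Lusin's theorem there is a compact set $S\subset U$ of positive measure, made of points with all the properties above, on which every map $x\mapsto\eta_{x,r}$ is continuous.

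Choose $x_0$ according to $\mu$, then $x_{n+1}\in f^{-1}(x_n)$ uniformly at random, and set $B_n:=A^n(x_n)$. By ergodicity, almost surely $x_n\in S$ for infinitely many $n$. By Lemma \ref{l:eigen}, $m_n:=(B_n)_*\eta_{x_n}$ is a martingale. So it converges almost surely to a probability measure $m_\infty$, whose expectation given $x_0$ is $\eta_{x_0}$. For every $i\ge1$ and every continuous $\varphi$, the orthogonality of the increments gives
\[
\sum_n\mathbb E\,|\langle m_{n+i}-m_n,\varphi\rangle|^2<\infty .
\]
Each continuation of length $i$ of the path has conditional probability $d^{-ki}$. Therefore, almost surely, $(B_nA^i(y_n))_*\eta_{y_n}\to m_\infty$ for all $i$ and for \emph{every} choice of points $y_n\in f^{-i}(x_n)$.

Consider a sequence of times $n$ along which $x_n\in S$, $x_n\to x$ and $B_n/\|B_n\|\to B$. Taking $y_n=\gamma^rx_n$, we find $B_*\eta_{x,r}=m_\infty$ for all $r$. By the Claim, $B$ has rank one, and $m_\infty$ is the Dirac mass at its image $e$. The law of $e$ given $x_0$ is $\eta_{x_0}$. So, for almost every $x_0$ and every $\ell$, we have $\ell e\ne0$ almost surely. It follows that, almost surely,
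\begin{equation}\label{e:contract}
\frac{\|\wedge^2B_n\|}{\|\ell B_n\|^2}\to0\qquad\text{as }n\to\infty\text{ with }x_n\in S .
\end{equation}

Consider now the Markov chain $(x_n,[\ell B_n],[\pi\wedge^2\!B_n])$, where $\pi$ is a covector on $\wedge^2\C^N$ and $\pi\wedge^2\!B_n$ denotes its product with the matrix $\wedge^2B_n$. As in Lemma \ref{l:stat}, a Ces\`aro limit starting from $\mu\otimes\vol\otimes\vol$ gives a stationary measure. For this measure,
\[
S_n:=\log\|\pi\wedge^2\!B_n\|-2\log\|\ell B_n\|
\]
is a sum of a stationary sequence. Its increments are dominated by $C\theta$, and are continuous outside a hypersurface of the base. Hence their mean passes to the Ces\`aro limit, and is equal to $\Lambda(F,\wedge^2A)-2\Lambda(p)=\chi_2(p)-\chi_1(p)$.

By \eqref{e:contract}, $S_n\to-\infty$ almost surely along the visits to $S$. By Kesten's lemma \cite{Ke}, sums of a stationary sequence which tend to $-\infty$ do so at least linearly. We apply this to the sequence induced on $\{x_0\in S\}$. Since the visits have positive frequency, Birkhoff's theorem shows that the mean $\chi_2(p)-\chi_1(p)$ is negative.
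\end{proof}

\begin{proof}[Proof of Theorem \ref{t:simple}]
The openness follows from Theorem \ref{t:cont}. Let $f$ be generic in the sense of Appendix \ref{app} and satisfy the conclusion of Lemma \ref{l:cycles}. This excludes only a countable union of proper real algebraic subsets.

Fix $1\le r<k$. The cocycle $(F,\wedge^rA_F)$ is strongly irreducible by Proposition \ref{p:irred}. By Theorem \ref{t:fakh}, the hypersurface $\Sigma$ contains finitely many preperiodic points. So all but finitely many cycles lie in $X^*$, and one of them is a non-resonant repelling cycle in $J$. The products of $r$ of its multipliers have pairwise distinct moduli. By Theorem \ref{t:criterion}, the top exponent of $(F,\wedge^rA_F)$ is simple. By \eqref{e:Df}, this means that $\chi_r(f)>\chi_{r+1}(f)$.
\end{proof}

\appendix

\section{Generic endomorphisms}\label{app}

Let $k\ge2$. We call $f\in\Hd$ \emph{generic} if it lies in no proper algebraic subset defined over $\mathbb Q$. We use the following result.

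\begin{theorem}[Fakhruddin \cite{Fa}]\label{t:fakh}
A generic endomorphism has no periodic irreducible subvariety other than points and $\Pk$, and every infinite set of its preperiodic points is Zariski dense.
\end{theorem}

We call a repelling cycle \emph{non-resonant} if the logarithms of the moduli of its $k$ multipliers are linearly independent over $\mathbb Q$.

\begin{lemma}\label{l:cycles}
Outside a countable union of proper real algebraic subsets of $\Hd$, every map has infinitely many non-resonant repelling cycles in its Julia set.
\end{lemma}

\begin{proof}
The variety $\{(f,x):f^n(x)=x\}$ is finite over $\Hd$, and its fibers have at most $d^{kn}+O(d^{(k-1)n})$ points. Call a component \emph{free} if it dominates $\Hd$ and the characteristic polynomial of $Df^n(x)$ defines a dominant map from it to $\C^k$.

Consider the map $(z_1^d+c_1,\dots,z_k^d+c_k)$ with all $|c_i|$ large. Its $n$-th iterate has $d^{kn}$ simple fixed points in $\C^k$. At each of them, the $i$-th multiplier is a non-constant function of $c_i$ alone. So these points lie on free components, and the free components have total degree at least $d^{kn}$. By (M1), every map outside a countable union of proper algebraic subsets has infinitely many repelling cycles in $J$ which lie on free components.

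On a free component, a non-trivial relation $\prod|\alpha_i|^{a_i}=1$, $a_i\in\mathbb Z$, between the multipliers defines a semialgebraic set with empty interior. Its image in $\Hd$ lies in a proper real algebraic subset. There are countably many components and relations, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:crit}
Let $f$ be generic. Then the form $\det DF$ is irreducible. Moreover, every irreducible hypersurface $D_0$ is the first term of a sequence of distinct irreducible hypersurfaces with $f(D_{n+1})=D_n$ and $D_{n+1}\ne C_f$.
\end{lemma}

\begin{proof}
For $z\ne0$, the linear map $F\mapsto DF(z)$ is onto the space of matrices. The determinant hypersurface is smooth outside the matrices of corank at least two, which have codimension four. By generic smoothness, the singular locus of the scheme $\{\det DF=0\}$ is empty or has codimension at least four in $\Pk$. Hence this hypersurface is reduced and irreducible.

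Suppose that $f^{-1}(D)=C_f$ for some hypersurface $D$. The ramification index along $C_f$ is two, so $(\det DF)^2\in\C[F_0,\dots,F_k]$. This is a Zariski closed condition on $\Hd$, defined over $\mathbb Q$. So it holds for all maps, and all maps satisfy $f^{-1}(f(C_f))=C_f$. This fails for
\[
F=(z_0^d,\ z_1^d+z_0^{d-1}z_2,\ z_2^d,\dots,z_k^d).
\]
Indeed, if $\zeta\ne1$ is a $d$-th root of unity and $a^d=1-\zeta$, the critical point $[1:0:1:\dots:1]$ has the same image as the non-critical point $[1:a:\zeta:1:\dots:1]$. Thus the sequence $(D_n)$ exists. Its terms are distinct by Theorem \ref{t:fakh}.
\end{proof}

\begin{proposition}\label{p:irred}
Let $f$ be generic and have infinitely many non-resonant repelling cycles. Then $(F,\wedge^rA_F)$ is strongly irreducible for $1\le r<k$.
\end{proposition}

\begin{proof}
Suppose not. Then there is an algebraic subset $Y$ of $\P(\wedge^rT^*\Pk)$, all of whose components dominate $\Pk$, which is invariant under $Df$ and whose general fiber is a finite union of proper linear subspaces. Let $\mathfrak h_x\subset\End(T_x\Pk)$ be the Lie algebra of the stabilizer of $Y_x$. Over a Zariski open set this is an algebraic subbundle, invariant under conjugation by $Df$. It is a proper subbundle, because ${\rm GL}_k$ is connected and acts irreducibly on $\wedge^r\C^k$.

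At a non-resonant point $x$ of period $s$, the map $Df^s(x)$ preserves $Y_x$ and generates a Zariski dense subgroup of a maximal torus. These points are Zariski dense by Theorem \ref{t:fakh}. So, for general $x$, the algebra $\mathfrak h_x$ contains the diagonal matrices in some basis. It is then spanned by the elementary matrices $E_{ab}$, where $(a,b)$ runs over a reflexive and transitive relation. In particular, it is an associative algebra. There are two cases.

\smallskip\noindent
\textbf{Case 1: the relation is symmetric.}
Then $\mathfrak h_x$ is block diagonal with at least two blocks. The projections onto the blocks form an invariant multivalued algebraic section of $\End(T\Pk)$. Let $Z$ be the algebraic set of the points near which this section is not a union of holomorphic sections. By invariance, $f^{-1}(Z)\subseteq Z\cup C_f$. By Lemma \ref{l:crit}, $Z$ contains no hypersurface. So $\Pk\setminus Z$ is simply connected, and each projection extends to a holomorphic endomorphism of $T\Pk$ by Hartogs' theorem. This is impossible, because all such endomorphisms are scalar.

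\smallskip\noindent
\textbf{Case 2: the relation is not symmetric.}
Then the radical of the associative algebra $\mathfrak h_x$ is non-zero and nilpotent. The images of its elements span an invariant distribution $V$ of rank between $1$ and $k-1$, which is a subbundle outside a set of codimension two.

The form $\det DF$ is, up to a constant, the product of the determinants of $Df$ on $V$ and on $T\Pk/V$. Since $T\Pk$ is ample, $T\Pk/V$ has positive degree, so the second factor is not constant. By Lemma \ref{l:crit}, the first factor is a non-zero constant. At a general point $x\in C_f$, the space $V_{f(x)}$ is then contained in the image of $Df(x)$, which is the tangent space of $D_0:=f(C_f)$. It follows that $V$ is tangent to all the hypersurfaces $D_n$ of Lemma \ref{l:crit}.

We now use the argument of Darboux and Jouanolou \cite{Jou}. In an affine chart, let $P_n$ be an equation of $D_n$, and let $\xi_a$ be finitely many polynomial vector fields spanning $V$ at a general point. The functions $\xi_a(P_n)/P_n$ are polynomials of bounded degree. So the finite sums $\sum c_n\,dP_n/P_n$, $c_n\in\C$, which vanish on $V$ form an infinite-dimensional space. Choose in it a basis $(\beta_i)$ of its span over the rational functions, and an element $\sum h_i\beta_i$ with some $h_i$ non-constant. All these differential forms are closed, so $\sum dh_i\wedge\beta_i=0$. Contracting with $\xi_a$ shows that the $h_i$ are first integrals of $V$.

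The field of rational first integrals of $V$ is stable under $f^*$, and has transcendence degree between $1$ and $k-1$. It defines a rational fibration preserved by $f$. Take a repelling periodic point at which this fibration is a submersion. The component of the fiber through this point is a periodic subvariety of dimension between $1$ and $k-1$. This contradicts Theorem \ref{t:fakh}.
\end{proof}

\end{document}
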